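\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\tN}{\widetilde{N}}

\title[Cotangent bundles at infinity]{Cotangent bundles at infinity:\\ exotic spheres and Reidemeister torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the symplectic geometry of a cotangent bundle outside a compact set can detect both the smooth structure and the Reidemeister torsion of the base. Let $\Sigma$ be a homotopy sphere of odd dimension $n$ such that $\Sigma\#\Sigma$ bounds no parallelizable manifold. We prove that the unit cotangent bundles of $\Sigma$ and $S^n$ are not contactomorphic, and that even their symplectizations are not symplectomorphic. We also prove that the unit cotangent bundles of two spherical space forms have symplectomorphic symplectizations if and only if the space forms are isometric. Both results come from one construction. If $T^*N$ looks like $T^*S^n$ at infinity, we use a Katok flow to close up two disjoint copies of the diagonal to an exact Lagrangian submanifold of $T^*(N\times N)$.
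\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about cotangent bundles far away from their zero sections. Let $M$ be a closed connected smooth manifold. The unit cotangent bundle $S^*M$ carries a canonical contact structure, whose symplectization is $T^*M\setminus M$ with the canonical symplectic form. We say that $T^*M$ and $T^*N$ are \emph{symplectomorphic at infinity} if there are compact sets $C$, $C'$ and a symplectomorphism
\begin{equation}\label{Phi}
\Phi: T^*M\setminus C\rightarrow T^*N\setminus C'
\end{equation}
such that a sequence tends to infinity in $T^*M$ if and only if its image does so in $T^*N$.

For $M$ we will take a \emph{spherical space form} $S^n/\Gamma$, where $\Gamma\subset O(n+1)$ is a finite group acting freely on the round sphere. When $n$ is odd and $\Gamma$ is cyclic, $M$ is a \emph{lens space}.

\begin{rmk}\label{conventions}
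(1) Each of the following gives a map (\ref{Phi}): a contactomorphism $S^*M\rightarrow S^*N$, a symplectomorphism $T^*M\rightarrow T^*N$, and a symplectomorphism of the symplectizations. In the first case we may compose with $p\mapsto -p$ to preserve coorientations. In the last case the two ends of a symplectization cannot be interchanged, since only one of them has finite volume.

(2) We write $\Theta_n$ for the group of oriented homotopy $n$-spheres and $bP_{n+1}$ for the subgroup of those that bound parallelizable manifolds. By \cite{KM}, for odd $n\geq 5$ the framed bordism class defines an isomorphism from $\Theta_n/bP_{n+1}$ to the cokernel of $J:\pi_n(O)\rightarrow\pi_n^s$.
\end{rmk}

In \cite{Saglam}, Sa\u glam recovered Reidemeister's classification of three-dimensional lens spaces of prime order from holomorphic curves in their symplectizations. He used a lifting method that he had also developed for their unit cotangent bundles. The question behind that work is whether a symplectization can see topology that is finer than the homotopy type. Our aim is to show that the symplectization of a unit cotangent bundle can see the two classical invariants of this kind.

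\begin{thm}\label{spheres}
Let $n\geq 5$ be odd and let $N$ be a closed connected manifold such that $T^*N$ and $T^*S^n$ are symplectomorphic at infinity. Then $N$ is a homotopy sphere and $N\#N\in bP_{n+1}$.
\end{thm}

\begin{thm}\label{lens}
Let $M$ be a lens space of dimension $n\geq 3$ and let $N$ be a closed connected manifold. Suppose that there is a symplectomorphism at infinity $\Phi$ from $T^*M$ to $T^*N$. Then there is a simple homotopy equivalence $M\rightarrow N$ that induces the same isomorphism of fundamental groups as $\Phi$.
\end{thm}

Neither conclusion follows from the smooth topology of the end. It is well known that $S^*\Sigma$ is diffeomorphic to $S^*S^n$ for every $\Sigma\in\Theta_n$, $n\geq5$. Likewise $S^*L(7,1)=L(7,1)\times S^2$ and $S^*L(7,2)=L(7,2)\times S^2$ are $h$-cobordant \cite{Milnor61}, so their symplectizations are diffeomorphic. In fact Courte \cite{Courte} showed that $L(7,2)\times S^2$ carries a contact structure whose symplectization is exact symplectomorphic to that of $S^*L(7,1)$. So symplectizations do not remember Reidemeister torsion in general. Theorem \ref{lens} shows that Courte's contact structure is not the canonical one.

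The two theorems have the following consequences.

\begin{cor}\label{exotic}
For every odd prime $p$ there is a homotopy sphere $\Sigma$ of dimension $n=2p^2-5$ such that $S^*\Sigma$ and $S^*S^n$ are diffeomorphic but not contactomorphic, and their symplectizations are not symplectomorphic. This holds for every exotic $13$-sphere.
\end{cor}
\begin{proof}
The class $\alpha_1\beta_1\in\pi_n^s$ has order $p$ in the cokernel of $J$ \cite{Ravenel}, and $\Theta_{13}\cong\Z_3$ with $bP_{14}=0$ \cite{KM}. Now apply Theorem \ref{spheres} and Remark \ref{conventions}.
\end{proof}

\begin{cor}\label{spaceforms}
Two spherical space forms of dimension $n\geq3$ have cotangent bundles that are symplectomorphic at infinity if and only if they are isometric.
\end{cor}
\begin{proof}
An isometry induces a symplectomorphism. Conversely, $\Phi$ identifies the two fundamental groups with one group $\Gamma$. If $n$ is even then $|\Gamma|\leq2$ and we are done. If $n$ is odd, let $V$ and $V'$ be the two orthogonal representations of $\Gamma$, and let $\Gamma_0\subset\Gamma$ be a cyclic subgroup. We lift $\Phi$ to the corresponding covers. Theorem \ref{lens} gives a simple homotopy equivalence $S(V)/\Gamma_0\rightarrow S(V')/\Gamma_0$ that induces the identity of $\Gamma_0$. By the theorem of Franz and de Rham \cite[\S 12]{Milnor66}, \cite[\S 30]{Cohen}, $V$ and $V'$ are then isomorphic as real representations of $\Gamma_0$. Since $\Gamma_0$ is arbitrary, $V$ and $V'$ have the same character. Hence they are conjugate in $O(n+1)$.
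\end{proof}

Results of this kind were known for symplectomorphisms of whole cotangent bundles. Abouzaid \cite{Abouzaid} proved that a homotopy $(4k+1)$-sphere which embeds as a Lagrangian in $T^*S^{4k+1}$ lies in $bP_{4k+2}$. Ekholm, Kragh and Smith \cite{EKS} extended this to all odd dimensions. Abouzaid and Kragh \cite{AK} proved that a closed exact Lagrangian in a cotangent bundle is simple homotopy equivalent to the base, and so classified the cotangent bundles of lens spaces; see also \cite{Kim}. Abouzaid, \'Alvarez-Gavela, Courte and Kragh \cite{AACK} proved that the normal invariant of such a Lagrangian is $2$-torsion. All of these arguments start from the image of the zero section, which is not available under the hypothesis (\ref{Phi}). The work on fillings of $S^*S^n$ in \cite{KZ,KO} concerns their diffeomorphism type, which does not distinguish $D^*\Sigma$ from $D^*S^n$. For three-dimensional contact manifolds, recent results on what a symplectization remembers can be found in \cite{Iida}.

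Our method is to produce a closed Lagrangian from the end. This is easy if $M$ has a nowhere vanishing closed $1$-form: a large multiple of its graph lies in the end, and a fibrewise translation of $T^*N$ makes it exact. A space form has no such form, so we work in $T^*N\times T^*N$ instead. The diagonal of this product is defined without any knowledge of the compact part of $T^*N$, and so is the graph of a symplectomorphism without fixed points. On $T^*S^n\setminus S^n$ there is a flow without short closed orbits that leads from the identity to any given fixed point free rotation. It is one of Katok's deformations of the geodesic flow \cite{Katok,Ziller}. Its trace joins the diagonal to the graph and gives a closed embedded Lagrangian. The construction is related to the description of the graph of a Dehn twist by Lagrangian surgery \cite{MakWu}.

We carry out the construction in Section 2. In Section 3 we compute the normal invariant of the Lagrangian and its intersection with a conormal bundle. In Section 4 we combine these computations with two rigidity theorems for closed exact Lagrangians. Theorem \ref{spheres} relies on the preprint \cite{AACK}, and Theorem \ref{lens} on Guillermou's quantization theorem \cite{Guillermou}.

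\begin{rmk}
We do not know whether the factor two in Theorem \ref{spheres} can be removed. The method says nothing about exotic spheres of even dimension. It also leaves open whether the end of $T^*M$ determines the simple homotopy type of an arbitrary $M$.
\end{rmk}

\section{Closed Lagrangians from the end: the general scheme}
From now on $n=2m-1\geq 3$ and $M=S^n/\Gamma$, and we fix a symplectomorphism at infinity $\Phi$ from $T^*M$ to $T^*N$. We let $\tN$ be the universal cover of $N$ and put $X=T^*\tN$. We write the points of $T^*S^n$ as pairs $(x,p)\in\R^{2m}\times\R^{2m}$ with $|x|=1$ and $\langle x,p\rangle=0$.

\subsection{The topology of the end}
\begin{lem}\label{topology}
The map $\Phi$ induces an isomorphism $\Gamma\cong\pi_1(N)$, and it lifts to a $\Gamma$-equivariant symplectomorphism at infinity from $T^*S^n$ to $X$. The manifold $\tN$ is a homotopy sphere. If $\eta$ is a nowhere vanishing $1$-form on $S^n$ and $R$ is large, then the graph of $R\eta$, followed by $\Phi$ and the projection, is a homotopy equivalence $S^n\rightarrow\tN$.
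\end{lem}
\begin{proof}
In $T^*N$ we have two cofinal systems of neighbourhoods of infinity: the complements of large disc bundles, and the images under $\Phi$ of the complements of large disc bundles. Within each system the inclusions are homotopy equivalences. Hence $\Phi$ induces a homotopy equivalence $S^*M\simeq S^*N$. Since $n\geq3$, this identifies $\pi_1(N)$ with $\Gamma$, and $\Phi$ lifts.

We get $S^*S^n\simeq S^*\tN$, so $H_k(\tN)=0$ for $0<k<n-1$. By Poincar\'e duality, the simply connected closed manifold $\tN$ is a homotopy sphere. Since $n$ is odd, $S^*\tN$ has a section, so $H_n(S^*\tN)\rightarrow H_n(\tN)$ is onto. The group $H_n(S^*S^n)\cong\Z$ is generated by any section. Thus the map in the statement has degree $\pm1$.
\end{proof}

We use the lift of $\Phi$ to identify the end of $X$ with the end of $T^*S^n$. If $H$ is a positive function on $T^*S^n\setminus S^n$ that is homogeneous of degree one and $R$ is large, we write $X_{H\leq R}$ for the complement of $\{H>R\}$ in $X$. This is a compact manifold with connected boundary, and it is a deformation retract of $X$.

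\subsection{Katok flows}
We split $\R^{2m}$ into $m$ orthogonal planes and let $\mathsf{J}$ be an orthogonal complex structure that preserves each of them. Given angles $\theta_1,\dots,\theta_m\in(0,\pi)$, we let $\Theta$ be multiplication by $\theta_j$ on the $j$-th plane and put
$$g=\exp(\mathsf{J}\Theta),\qquad A=\mathsf{J}(\Theta-\pi).$$
We use the same letter for an orthogonal map and for its cotangent lift. Since $\|A\|<\pi$, the function
\begin{equation}\label{K}
K(x,p)=\pi|p|+\langle p,Ax\rangle
\end{equation}
is positive on $T^*S^n\setminus S^n$. We denote its Hamiltonian flow by $\phi_t$.

The map $(x,p)\mapsto z=|p|x+ip$ identifies $T^*S^n\setminus S^n$ with the cone $\{z\neq 0,\ \sum_k z_k^2=0\}$ in $\R^{2m}\otimes\C$. On this cone the flow of $|p|$ is $z\mapsto e^{-it}z$ and the flow of $\langle p,Ax\rangle$ is $z\mapsto e^{tA}z$. These flows commute, so $\phi_t=e^{-i\pi t}e^{tA}$. Let $V_j^{\pm}$ be the line in the complexified $j$-th plane on which $\mathsf{J}=\pm i$. Then
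\begin{equation}\label{eigen}
\phi_t=e^{-it(2\pi-\theta_j)}\ \textrm{ on }V_j^+,\qquad \phi_t=e^{-it\theta_j}\ \textrm{ on }V_j^-.
\end{equation}
Since $g=e^{\pm i\theta_j}$ on $V_j^\pm$, we read off the following.

\begin{lem}\label{katok}
The flow $\phi_t$ commutes with $g$ and satisfies $\phi_1=g$. For $0<t\leq1$ the map $\phi_t$ has no fixed points.
\end{lem}

\subsection{Closing up the diagonal}
Let $X^-$ denote $X$ with the opposite symplectic form. Changing the sign of the first covector identifies $X^-\times X$ with $T^*(\tN\times\tN)$. Suppose that
\begin{equation}\label{sigma}
\begin{array}{c}
\sigma:X\rightarrow X\textrm{ is a symplectomorphism without fixed points,}\\
\textrm{and }\sigma=g\textrm{ outside a compact set.}
\end{array}
\end{equation}
We choose $R$ so large that $\{K\geq R\}$ lies in the end of $X$ and $\sigma=g$ there. We fix a small $\delta>0$ and a smooth embedded arc $a\subset[R,R+1]\times[0,1]$, with coordinates $(K,t)$, such that
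\begin{itemize}
\item $a$ starts at $(R,0)$ along the line $t=0$ and ends at $(R,1)$ along the line $t=1$,
\item $a$ meets every line $t={\rm const}\in(0,1)$ exactly once,
\item $K=R+1$ on the part of $a$ where $\delta\leq t\leq1-\delta$.
\end{itemize}
We define
\begin{equation}\label{L}
\begin{aligned}
L={}&\{(w,w)\;|\;w\in X_{K\leq R}\}\;\cup\;\{(w,\phi_t w)\;|\;(K(w),t)\in a\}\\
&\cup\;\{(w,\sigma w)\;|\;w\in X_{K\leq R}\}.
\end{aligned}
\end{equation}

\begin{prop}\label{lagrangian}
The set $L$ is a closed, simply connected, embedded Lagrangian submanifold of $X^-\times X$. There is a compact codimension zero submanifold $Z\subset X\times\R$ and a diffeomorphism $\partial Z\rightarrow L$ of the form $(w,t)\mapsto(w,w')$.
\end{prop}
\begin{proof}
By Lemma \ref{katok}, the map $(w,t)\mapsto(w,\phi_tw)$ is injective on $\{K\geq R\}\times[0,1]$. It is an immersion because $dK\neq0$. It pulls the symplectic form of $X^-\times X$ back to $\pm dK\wedge dt$, which vanishes when $(K,t)$ is restricted to a curve. So the middle piece of (\ref{L}) is an embedded Lagrangian.

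Near its two ends the middle piece lies in the diagonal and in the graph of $\phi_1=g=\sigma$. Thus the three pieces fit together smoothly. The first and the last piece are disjoint because $\sigma$ has no fixed points. They meet the middle piece only along their boundaries.

Let $Z$ be the union of $X_{K\leq R}\times[0,1]$ with the set of all $(w,t)$ such that $(K(w),t)$ lies in the closed region between $a$ and the line $K=R$. Then (\ref{L}) is a parametrization of $L$ by $\partial Z$. This boundary is the double of the simply connected manifold $X_{K\leq R}$ along its connected boundary, so it is simply connected.
\end{proof}

If $\Gamma$ is cyclic of order at least three, a deck transformation will serve as $\sigma$. If $\Gamma$ is trivial, no symmetry of $X$ is given to us, and we find $\sigma$ by Morse theory.

\begin{lem}\label{pushoff}
Let $\Gamma$ be trivial and $n\geq5$. For small $\varepsilon>0$ there is a map $\sigma$ that satisfies (\ref{sigma}) with $g=\exp(\varepsilon\mathsf{J})$.
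\end{lem}
\begin{proof}
The function $h(x,p)=\langle p,\mathsf{J}x\rangle$ generates the flow $\exp(t\mathsf{J})$. It has no critical points and satisfies $|h|\leq|p|$. We first extend it from a neighbourhood of infinity to all of $X$ without critical points.

Choose $r$ such that $\{|p|\geq r\}$ lies in the end of $X$, and choose $r<c<r'$. Put
$$\Omega=X_{|p|\leq r'}\setminus\{|h|>c\}.$$
This is a compact cobordism between the manifolds with boundary $\partial_\pm\Omega=\{h=\pm c,\ |p|\leq r'\}$. On the remaining part $\{|p|=r',\ |h|\leq c\}$ of its boundary, the restriction of $h$ has no critical points, since $c<r'$.

Each of the two caps $\{\pm h\geq c,\ |p|\leq r'\}$ deformation retracts to $\partial_\pm\Omega$, so $\Omega\rightarrow X$ is a homotopy equivalence. Moreover $\partial_\pm\Omega$ is a disc bundle over the section $p=\pm c\,\mathsf{J}x$. By Lemma \ref{topology}, both inclusions $\partial_\pm\Omega\rightarrow\Omega$ are homotopy equivalences. Thus $\Omega$ is a simply connected $h$-cobordism of dimension $2n\geq 10$, trivialized by $h$ along its side. The $h$-cobordism theorem gives a function on $\Omega$ that has no critical points and agrees with $h$ near $\partial\Omega$. We extend it by $h$ to a function $h'$ on $X$.

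Let $\sigma$ be the time $\varepsilon$ map of the Hamiltonian flow of $h'$. On $\{|p|\geq r'\}$ it equals $\exp(\varepsilon\mathsf{J})$, which has no fixed points. The set $X_{|p|\leq r'}$ is compact and invariant, and the Hamiltonian vector field does not vanish on it. So $\sigma$ has no fixed points there either, once $\varepsilon$ is small.
\end{proof}

\section{Computations: normal invariants and intersections}
\begin{center}
\emph{The normal invariant}
\end{center}

Let $\Gamma$ be trivial and $n\geq5$, so that $N$ is a homotopy sphere. Let $L$ be given by Lemma \ref{pushoff} and Proposition \ref{lagrangian}, and let
$$f=(f_1,f_2):L\rightarrow N\times N$$
be the projection. We fix a stable framing of $N$ and write $[N]\in\pi_n^s$ for its framed bordism class.

We recall the following description of normal invariants, see \cite{MM}. Let $B$ be a closed stably framed manifold. Atiyah duality identifies the framed bordism group $\Omega^{\rm fr}_{\dim B}(B)$ with the stable cohomotopy ring $\pi^0_s(B_+)$. The identity map corresponds to $1$, and taking the transverse preimage of a framed submanifold corresponds to restriction. A homotopy equivalence of degree one from a stably framed manifold to $B$ therefore defines a map $B\rightarrow SG$. Up to a sign convention, its composition with $SG\rightarrow G/O$ is the normal invariant of the homotopy equivalence.

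\begin{lem}\label{normal}
Suppose that $f$ is a homotopy equivalence. Then the restriction of its normal invariant to $\{q\}\times N$ is, up to sign, the image of $[N]$ under $\pi_n^s=\pi_n(SG)\rightarrow\pi_n(G/O)$.
\end{lem}
\begin{proof}
The stable framing of $N$ induces stable framings of $X$, of $Z$ and of $L=\partial Z$. Reversing the last two if necessary, we assume that $f$ has degree one. By Proposition \ref{lagrangian}, the map $f_1$ extends to
$$Z\subset X\times\R\rightarrow X\rightarrow N.$$
We may take $q$ to be a regular value of both $f_1$ and this extension. Then $P=f_1^{-1}(q)$ bounds the preimage of $q$ in $Z$ as a framed manifold. Hence $[P]=0$ in $\pi_n^s$.

The restriction of the class of $f$ to $\{q\}\times N$ is represented by the degree one map $f_2:P\rightarrow N$. Its difference from the class of ${\rm id}_N$ has degree zero, so it lies in the summand $\Omega_n^{\rm fr}({\rm pt})$ of $\Omega_n^{\rm fr}(N)$. This difference is the element of $\pi_n(SG)$ that we are looking for. Pushing forward to a point shows that it equals $[P]-[N]=-[N]$.
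\end{proof}

\begin{center}
\emph{The intersection with a conormal bundle}
\end{center}

Now let $\Gamma$ be cyclic of order at least three, with generator $g$. Since $g$ and $g^2$ act freely on $S^n$, the matrix $g$ has no eigenvalue $\pm1$. So we can choose $\mathsf{J}$ such that $g=\exp(\mathsf{J}\Theta)$ with all $\theta_j\in(0,\pi)$. For each $j$ we let $\gamma_j\in\Gamma$ be the generator that rotates the $j$-th plane by $2\pi/|\Gamma|$.

By Lemma \ref{topology}, the deck transformation $\sigma=g$ of $X$ satisfies (\ref{sigma}). The Lagrangian $L$ is invariant under the diagonal action of $\Gamma$, which is free. We obtain a closed connected Lagrangian
$$\overline{L}=L/\Gamma\subset T^*B,\qquad B=(\tN\times\tN)/\Gamma.$$
It is exact because its fundamental group is finite. We embed $N$ in $B$ by $[q]\mapsto[q,g^{-1}q]$. The conormal bundle of this submanifold is
$$\nu^*N=\{(w,g^{-1}w)\;|\;w\in X\}/\Gamma.$$

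\begin{lem}\label{circles}
After a Hamiltonian isotopy, $\overline{L}$ intersects $\nu^*N$ cleanly along $m$ circles. With suitable orientations, their projections to $N$ represent $\gamma_1,\dots,\gamma_m$.
\end{lem}
\begin{proof}
The first and the last piece of (\ref{L}) miss the graph of $g^{-1}$, because $g$ and $g^2$ act freely on $X$. On the middle piece we have to solve $g\phi_tz=z$ with $0\leq t\leq1$. By (\ref{eigen}), the map $g\phi_t$ acts on $V_j^-$ by $e^{-i(1+t)\theta_j}\neq1$. It acts on $V_j^+$ by $e^{i(\theta_j-t(2\pi-\theta_j))}$, which equals $1$ exactly when
$$t=t(\theta_j),\qquad t(\theta):=\frac{\theta}{2\pi-\theta}\in(0,1).$$
We take the constant $\delta$ in the definition of the arc $a$ so small that all these times lie in $(\delta,1-\delta)$.

For each value $\theta$ among the $\theta_j$, let $E_\theta$ be the sum of the lines $V_j^+$ with $\theta_j=\theta$. The quadratic form $\sum z_k^2$ vanishes on $E_\theta$, so $E_\theta\setminus\{0\}$ lies in our cone. Hence $L$ meets the graph of $g^{-1}$ in the disjoint union of the spheres
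$$S_\theta=E_\theta\cap\{K=R+1\}.$$

We check that the intersection is clean at $z\in S_\theta$. A common tangent vector is given by a vector $v$ tangent to $\{K=R+1\}$ and a number $s$ such that
$$(g\phi_{t(\theta)}-1)\,v=-s\,X_K(z),$$
where $X_K$ is the Hamiltonian vector field of $K$. The map $g\phi_{t(\theta)}$ is unitary with fixed space $E_\theta$, so the left hand side is orthogonal to $E_\theta$. By (\ref{eigen}), $X_K(z)$ is a non-zero vector in $E_\theta$. Therefore $s=0$ and $v\in T_zS_\theta$.

So $\overline{L}$ meets $\nu^*N$ cleanly along the lens spaces $S_\theta/\Gamma$. Near a clean component, $\overline{L}$ is the conormal bundle of that component in a Weinstein neighbourhood of $\nu^*N$ \cite{Pozniak}. Translating by the differential of a small function, suitably cut off, replaces the component by the critical set of any given Morse--Bott function on it. We use the function $\sum_j j\,|z^{(j)}|^2/|z|^2$, where $z^{(j)}$ is the component of $z$ in $V_j^+$. Its critical set consists of the circles $(V_j^+\cap S_\theta)/\Gamma$, one for each $j$ with $\theta_j=\theta$. The $j$-th circle represents $\gamma_j^{\pm1}$ in $\pi_1(\nu^*N)=\pi_1(N)=\Gamma$.
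\end{proof}

\section{Applications}
\subsection{The proof of Theorem \ref{spheres}}
We use the following result. Its first assertion is due to Abouzaid and Kragh \cite{AK}.

\begin{thm}[\cite{AACK}]\label{aack}
Let $B$ be a closed connected manifold and let $L\subset T^*B$ be a closed connected exact Lagrangian submanifold. Then the projection $L\rightarrow B$ is a homotopy equivalence, and its normal invariant $\nu\in[B,G/O]$ satisfies $2\nu=0$.
\end{thm}

By Lemma \ref{topology}, $N$ is a homotopy sphere. Lemma \ref{pushoff} and Proposition \ref{lagrangian} give a closed Lagrangian $L\subset T^*(N\times N)$, which is exact because it is simply connected. By Theorem \ref{aack} and Lemma \ref{normal}, the class $2[N]$ maps to zero in $\pi_n(G/O)$. The sequence
$$\pi_n(O)\xrightarrow{\;J\;}\pi_n^s\longrightarrow\pi_n(G/O)$$
is exact, so $2[N]$ lies in the image of $J$. By Remark \ref{conventions}, $N\#N\in bP_{n+1}$. \qed

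\subsection{The proof of Theorem \ref{lens}}
We need to pass from the circles of Lemma \ref{circles} to the cell structure of $N$. This is done by the following relative version of the theorem of \cite{AK}, whose proof we postpone to the next subsection.

\begin{prop}\label{torsion}
Let $B$ be a closed connected manifold and let $L\subset T^*B$ be a closed connected exact Lagrangian submanifold. Let $N\subset B$ be a closed connected submanifold of dimension at least three with abelian fundamental group $\Gamma$. Suppose that $L$ intersects $\nu^*N$ cleanly along circles $C_1,\dots,C_m$, whose projections to $N$ represent $\gamma_1,\dots,\gamma_m\in\Gamma$.

Then there are integers $d_j$ and signs $\epsilon_j$ with the following property. The cellular cochain complex of $N$ with coefficients in $\Z[\Gamma]$ is simple homotopy equivalent to a based complex $D$ that has a filtration by based subcomplexes whose successive quotients are, in some order, the complexes
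\begin{equation}\label{Dj}
D_j=\Big(\Z[\Gamma]\xrightarrow{\;1-\epsilon_j\gamma_j\;}\Z[\Gamma]\Big)\quad\textrm{in degrees }d_j,\ d_j+1.
\end{equation}
\end{prop}

Let $M=S^{2m-1}/\Gamma$ be a lens space, and choose $\mathsf{J}$ commuting with $\Gamma$. The $1$-form $\eta=\mathsf{J}x$ is $\Gamma$-invariant. So Lemma \ref{topology} gives a homotopy equivalence $e:M\rightarrow N$ that induces the same isomorphism of fundamental groups as $\Phi$. If $|\Gamma|\leq2$, the Whitehead group vanishes and we are done. Otherwise we apply Proposition \ref{torsion} to the Lagrangian of Lemma \ref{circles}. We get a complex $D$ with $2m$ generators, and we now determine its degrees and signs.

Let $p$ be a prime dividing $|\Gamma|$. Then $H^k(N;\Z_p)\cong H^k(M;\Z_p)\neq0$ for $0\leq k\leq2m-1$. Hence $D$ has exactly one generator in each of these degrees. After renumbering we have $d_j=2j-2$, and $D$ reads as
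$$\Z[\Gamma]\xrightarrow{1-\epsilon_1\gamma_1}\Z[\Gamma]\xrightarrow{\;b_1\;}\Z[\Gamma]\xrightarrow{1-\epsilon_2\gamma_2}\cdots\xrightarrow{b_{m-1}}\Z[\Gamma]\xrightarrow{1-\epsilon_m\gamma_m}\Z[\Gamma].$$
We tensor with the trivial representation $\Q$. Since $H^0(N;\Q)\neq0$, we have $\epsilon_1=1$. Suppose that $\epsilon_j=1$ and $j<m$. Since $H^{2j-1}(N;\Q)=0$, the augmentation of $b_j$ is not zero. As consecutive differentials compose to zero, $\epsilon_{j+1}=1$. Thus all signs are positive.

Let $\rho:\Gamma\rightarrow\C^*$ be a non-trivial character. Each $\gamma_j$ generates $\Gamma$, so each $D_j$ becomes acyclic with coefficients in $\rho$. Since all $d_j$ are even, multiplicativity of torsion shows that the Reidemeister torsion of $N$ is
$$\prod_{j=1}^m\big(1-\rho(\gamma_j)\big)\quad\textrm{modulo }\pm\rho(\Gamma),$$
in the convention in which (\ref{Dj}) with $d_j=0$ has torsion $1-\rho(\gamma_j)$. This is also the torsion of $M$, as one sees from its standard cell structure \cite[\S12]{Milnor66}.

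For a finite cyclic group, the Whitehead group is the group of units of $\Z[\Gamma]$ modulo $\pm\Gamma$, and every unit of finite order lies in $\pm\Gamma$; see \cite[\S11]{Cohen}. The Whitehead torsion of $e$ is therefore represented by a unit. We have just shown that every non-trivial character sends this unit to a root of unity, and the trivial character sends it to $\pm1$. So the unit has finite order, and $e$ is simple. \qed

\subsection{Torsion control via microlocal tools}
It remains to prove Proposition \ref{torsion}. As in \cite{EG,AK}, the principle is that an acyclic complex which comes from a simply connected region carries no torsion. We implement it with sheaves. All sheaves are bounded complexes of sheaves of abelian groups, and $SS$ denotes the microsupport \cite{KS}.

Let $S:L\rightarrow\R$ be a primitive of the Liouville form. We write $(y,t;\xi,\tau)$ for the points of $T^*(B\times\R)$ and put
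$$\Lambda=\{(y,S(y,\xi);-\tau\xi,\tau)\;|\;(y,\xi)\in L,\ \tau>0\}.$$

\begin{thm}[Guillermou \cite{Guillermou}]\label{guillermou}
There is a sheaf $F$ on $B\times\R$ whose microsupport outside the zero section is $\Lambda$, which is simple along $\Lambda$, and which satisfies $F=0$ for $t\ll0$ and $F=\Z$ for $t\gg0$.
\end{thm}

Here \emph{simple} means that the microlocal stalks are $\Z$ up to a shift. We will restrict $F$ to the graphs of a finite increasing sequence of functions on $N$. This interpolates between the zero sheaf and the constant sheaf, and we compute the torsion one step at a time.

\subsubsection{Based complexes of sheaves}
Fix a smooth triangulation of $N$. We call a sheaf $\mathcal{G}$ on $N$ \emph{finite} if $\RG_c(\alpha;\mathcal{G})$ is a perfect complex of abelian groups for every open simplex $\alpha$. Let $\Z[\Gamma]$ also denote the local system of the universal cover. The skeleta filter $\RG(N;\mathcal{G}\otimes\Z[\Gamma])$, and the quotients are sums of the complexes $\RG_c(\alpha;\mathcal{G})\otimes\Z[\Gamma]$.

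For finite $\mathcal{G}$ we replace each $\RG_c(\alpha;\mathcal{G})$ by a finite based free complex over $\Z$. This gives a finite based free complex $C(\mathcal{G})$ over $\Z[\Gamma]$. Since the trivial group has no Whitehead torsion, $C(\mathcal{G})$ is well defined up to simple homotopy equivalence. The following properties are immediate from the construction.
\begin{enumerate}[label=\textrm{(C\arabic*)}]
\item\label{C1} $C(\Z_N)$ is the cellular cochain complex of $N$.
\item\label{C2} An exact triangle of finite sheaves gives, up to simple homotopy equivalence, a based short exact sequence of complexes.
\item\label{C3} Suppose that every closed simplex meeting the support of $\mathcal{G}$ lies in a connected open set $U$. Then $C(\mathcal{G})$ is induced from a finite based free complex over $\Z[\pi_1U]$ that computes $\RG(U;\mathcal{G}\otimes\Z[\pi_1U])$.
\end{enumerate}

\subsubsection{The sequence of functions}
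We have $\dim N\geq3$. After a small Hamiltonian isotopy that preserves $\nu^*N$, the circles $C_j$ therefore project to disjoint embedded circles $\overline{C}_j\subset N$. We choose disjoint tubular neighbourhoods $U_j$ of these circles, and functions $\chi_j:N\rightarrow[0,1]$ with compact support in $U_j$ that equal $1$ near $\overline{C}_j$. The Liouville form vanishes on $\nu^*N$, so $S$ has a constant value $c_j$ on $C_j$.

Consider the compact set
$$\Lambda_N=\{(y,\xi|_{T_yN},S(y,\xi))\;|\;(y,\xi)\in L,\ y\in N\}\subset J^1N.$$
We call a smooth function on $N$ \emph{regular} if its $1$-jet misses $\Lambda_N$. Where a function is locally constant, its $1$-jet can meet $\Lambda_N$ only at points that come from $L\cap\nu^*N$. In particular, every constant other than the $c_j$ is regular. A \emph{step} is a pair of functions $u\leq v$, and its support is that of $v-u$. We call the step \emph{regular} if all the functions $(1-s)u+sv$, $s\in[0,1]$, are regular.

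Let $c$ be one of the values $c_j$ and let $\kappa>0$ be small. We pass from $c-\kappa$ to $c+\kappa$ as follows. First we add $2\kappa\chi_j$ for each $j$ with $c_j=c$, one after the other. We call these the \emph{critical steps}. Then we pass to $c+\kappa$ in one more step. All the interpolating functions are $C^1$-close to $c$. So their $1$-jets can meet $\Lambda_N$ only near the circles $\overline{C}_j$ with $c_j=c$, where the functions are locally constant. It follows that the last step is regular. It also follows that the $j$-th critical step meets $\Lambda_N$ only for $s=1/2$, and only along $C_j$.

Every regular step $(u,v)$ can be divided into regular steps with supports in balls. Indeed, let $\psi_1,\dots,\psi_l$ be a partition of unity subordinate to a cover by balls. For large $k$ we use the functions
$$u+\frac{i+\psi_1+\dots+\psi_{i'}}{k}\,(v-u),\qquad 0\leq i<k,\quad 0\leq i'\leq l.$$
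They are $C^1$-close to the segment from $u$ to $v$, and regularity is an open condition.

Altogether, for a large constant $T$, we obtain a sequence
$$-T=u_0\leq u_1\leq\dots\leq u_r=T$$
that consists of $m$ critical steps, the $j$-th with support in $U_j$, and of regular steps with supports in balls. We choose the triangulation so fine that the closed simplices meeting the support of a step lie in the corresponding ball or in $U_j$.

By monotonicity, no $u_i$ takes the value $c_j$ on $\overline{C}_j$. So the graphs of the $u_i$ miss the points of $B\times\R$ that lie under the lifts of the circles $C_j$ to $\Lambda$. We lift each simplex to each of these graphs. The conormal bundles of the lifted closed simplices define finitely many compact Legendrians in the cosphere bundle of $B\times\R$. A small generic Legendrian perturbation, supported away from the $C_j$, makes $\Lambda$ disjoint from all of them. It keeps $L$ embedded and exact, and it does not change the properties of the steps. We apply Theorem \ref{guillermou} after this perturbation. We write $F_i$ for the restriction of $F$ to the graph of $u_i$, viewed as a sheaf on $N$.

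\begin{lem}\label{finite}
The sheaves $F_i$ are finite.
\end{lem}
\begin{proof}
Outside the projection of $\Lambda$, the sheaf $F$ is locally constant. A generic line $\{y\}\times\R$ crosses this projection transversally in finitely many points, and each crossing changes the stalk by finitely many shifted copies of $\Z$. Since $F=0$ for $t\ll0$, the stalks outside the projection of $\Lambda$ are perfect.

Let $\overline{\alpha}$ be a lifted closed simplex. The conormal bundles of its faces miss $\Lambda$. By non-characteristic deformation \cite[Proposition 2.7.2]{KS}, we have $\RG(\overline{\alpha};F)\cong\RG(W;F)$ for a small open neighbourhood $W$ with smooth boundary. We write $W$ as a regular sublevel set of a generic proper function that is bounded below. Over $W$ the differential of this function meets $SS(F)$ in finitely many points. These are transverse intersections with $\Lambda$, and non-degenerate critical points outside the projection of $\Lambda$. The local Morse group is a shift of $\Z$ in the first case \cite[\S7.5]{KS}, and a shift of a perfect stalk in the second. By the microlocal Morse lemma \cite[\S5.4]{KS}, $\RG(\overline{\alpha};F)$ is perfect. The statement for open simplices follows by induction on the dimension.
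\end{proof}

\subsubsection{Proof of Proposition \ref{torsion}}
Since $\Lambda\subset\{\tau>0\}$, the submanifolds $N\times\R$ and $\{y\}\times\R$ are non-characteristic for $F$. Hence the microsupport of $F|_{N\times\R}$ outside the zero section lies in the cone over $\Lambda_N$. On each line $\{y\}\times\R$ the microsupport lies in $\{\tau\geq0\}$, so the sections of $F$ over $\{y\}\times(-\infty,t]$ are given by the stalk at $(y,t)$. Thus $F_i$ is the direct image in $N$ of the restriction of $F$ to $\{(y,t)\;|\;y\in N,\ t\leq u_i(y)\}$. Restriction gives morphisms
$$\Z_N=F_r\rightarrow F_{r-1}\rightarrow\dots\rightarrow F_0=0.$$
Let $\mathcal{G}_i$ be the fibre of $F_i\rightarrow F_{i-1}$. It is finite by Lemma \ref{finite}, and its support lies in that of the step $(u_{i-1},u_i)$. By \ref{C1} and \ref{C2}, the cellular cochain complex of $N$ is simple homotopy equivalent to a based filtered complex with quotients $C(\mathcal{G}_i)$.

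Suppose first that the step is regular. The interpolating graphs are non-characteristic for $F|_{N\times\R}$, so $\RG(N;\mathcal{G}_i)=0$ by the microlocal Morse lemma. By \ref{C3}, the complex $C(\mathcal{G}_i)$ is induced from an acyclic based complex over $\Z$. Hence it is simple homotopy equivalent to zero.

Now consider the $j$-th critical step, and let $\mathcal{E}$ be any local system on $U_j$. The interpolating graphs are non-characteristic except at one instant, when the graph is $\{t=c_j\}$ near $\overline{C}_j$. The microlocal Morse lemma gives
$$\RG(U_j;\mathcal{G}_i\otimes\mathcal{E})\cong\RG(U_j;\mathcal{V}\otimes\mathcal{E}),\qquad \mathcal{V}=\RG_{\{t\geq c_j\}}(F|_{U_j\times\R})\big|_{\{t=c_j\}}.$$
Up to a shift and an orientation twist, $\mathcal{V}$ is the direct image of the microlocalization of $F$ along $U_j\times\{c_j\}$, restricted to $\{\tau>0\}$ \cite[\S4.3]{KS}. This microlocalization is supported on the intersection of $\Lambda$ with the conormal bundle of $U_j\times\{c_j\}$, which is the cone over $C_j$. The intersection is clean and $F$ is simple. Therefore the microlocalization is, up to a shift, a local system of rank one on this cone; see \cite[\S7.5]{KS} and \cite[\S4]{Ike}. So $\mathcal{V}$ is a shifted local system on $\overline{C}_j$ with stalk $\Z$ and some monodromy $\epsilon_j=\pm1$.

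We take $\mathcal{E}=\Z[\pi_1U_j]=\Z[\gamma^{\pm1}]$. The complex in \ref{C3} is then quasi-isomorphic to a shift of
$$\Z[\gamma^{\pm1}]\xrightarrow{\;1-\epsilon_j\gamma\;}\Z[\gamma^{\pm1}].$$
Both complexes are finite and free, so they are homotopy equivalent. The Whitehead group of $\Z$ vanishes \cite[\S11]{Cohen}, so the equivalence is simple. Inducing along $\gamma\mapsto\gamma_j$ shows that $C(\mathcal{G}_i)$ is simple homotopy equivalent to a complex $D_j$ of the form (\ref{Dj}).

Finally, replacing a quotient of a based filtered complex by a simple homotopy equivalent complex does not change the simple homotopy type of the total complex. We replace $C(\mathcal{G}_i)$ by zero for each regular step and by $D_j$ for the $j$-th critical step. This gives the complex $D$ and completes the proof. \qed

\end{document}
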